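\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Heis}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ker}{\mathrm{Ker}}

\begin{document}

\title[Casson invariant and Schr\"odinger representations]{The Casson invariant on the Johnson filtration and Schr\"odinger representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Casson invariant takes every integer value on every term of the Johnson filtration, in every genus $g\geq 2$. This remains true after intersecting with an arbitrary finite index subgroup of the mapping class group. In particular, the Rochlin invariant of a homology sphere cannot be read from the action of a Heegaard gluing map on any nilpotent or finite quotient of the surface group. Surjectivity was previously known for the first four terms of the filtration.

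The proof compares the cocycle of a projective action of mapping classes on Schr\"odinger representations with Deligne's central extension of the symplectic group. As an application, we show that the finite residual of the mapping class group modulo a term of the rational lower central series of the Torelli group, from the third term on, is generated by a central element of Casson invariant one.
\end{abstract}

\maketitle

\section{Introduction}

Every integral homology 3-sphere is obtained from $S^3$ by cutting along a Heegaard surface and regluing by an element of the Torelli group. Invariants of homology spheres thus become functions of mapping classes. Birman and Craggs \cite{BC} discovered that the Rochlin invariant becomes a homomorphism, and Morita \cite{Mo1,Mo2} extended this analysis to its integral lift, the Casson invariant. A central question in this subject is how much of these invariants is visible in the action of the gluing map on nilpotent quotients of the surface group.

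Let $\Sigma$ be a compact connected oriented surface of genus $g\geq 2$ with one boundary component. Write $\pi$ for its fundamental group, based on the boundary, and $\Mod$ for its mapping class group. The {\em Johnson filtration} is defined by
$$J_k=\Ker\left(\Mod\to \mathrm{Aut}(\pi/\gamma_{k+1}\pi)\right),$$
where $\gamma_1\pi=\pi$ and $\gamma_{k+1}\pi=[\pi,\gamma_k\pi]$. Its first term is the Torelli group $\I=J_1$. We view $\Sigma$ as the standard Heegaard surface of $S^3$ with a disc removed. For $f\in\I$, let $S^3_f$ be the homology sphere obtained by regluing with $f$, and let $\lambda(f)$ be its Casson invariant. The Rochlin invariant of $S^3_f$ is $\lambda(f)$ modulo $2$.

Morita proved that $\lambda$ is a homomorphism on $J_2$ and that every homology sphere comes from $J_2$ in some genus. Pitsch \cite{Pi} showed that $J_3$ suffices; see also Massuyeau--Meilhan \cite{MM}. Faes \cite{Fa} obtained the same for $J_4$, by constructing an element of $J_4$ with Casson invariant one. The pattern stops there: Pitsch and Riba \cite{PR} found that the Poincar\'e sphere does not come from $J_5$. On the other hand, Hain \cite{Ha2} proved that $\lambda(J_k)\neq 0$ for all $k$ when $g\geq 3$. His argument is rational and gives no bound on the index of $\lambda(J_k)$ in $\Z$. To our knowledge, even the parity of this index was unknown for $k\geq 5$.

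\begin{problem}\label{problem}
Determine $\lambda(J_k)$ for all $k$. In particular, does the Rochlin invariant vanish on $J_k$ for large $k$?
\end{problem}

We solve this problem with the help of the {\em Heisenberg group} $\Heis(\Sigma)=\Z\times H$, where $H=H_1(\Sigma,\Z)$ and
$$(m,x)(n,y)=(m+n+x.y,\,x+y).$$
Here $x.y$ is the intersection number. Blanchet, Palmer and Shaukat \cite{BPS} showed that the natural action of $\Mod$ on $\Heis(\Sigma)$ differs from the symplectic one by a crossed homomorphism. Andreev, Beliakova and Blanchet \cite[Section 4]{ABB} studied the resulting projective action on the finite dimensional Schr\"odinger representations at odd roots of unity. They identified its cocycle with Morita's intersection cocycle and deduced that the action is not linearizable. We use this anomaly to produce mapping classes.

Our main result is the following.

\begin{theorem}\label{thm:main}
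Let $g\geq 2$ and $k\geq 3$. For every finite index subgroup $\Gamma$ of $\Mod$, the homomorphism
$$\lambda: J_k\cap\Gamma\longrightarrow\Z$$
is surjective.
\end{theorem}

\begin{corollary}\label{cor:rochlin}
For every $k$ and every integer $l$, some homology sphere with Casson invariant $l$ has a genus two Heegaard splitting with gluing map in $J_k$. In every genus $g\geq2$, the Rochlin invariant is non zero on $J_k$, and $J_k$ is not contained in $[\I,\I]$.
\end{corollary}

Theorem \ref{thm:main} is a special case of a statement about linear representations.

\begin{theorem}\label{thm:unipotent}
Let $g\geq 2$, and let $\rho:\Mod\to\GL_m(\Q)$ be a representation in which $\I$ acts by unipotent matrices. For every finite index subgroup $\Gamma$ of $\Mod$,
$$\lambda(J_3\cap\Gamma\cap\Ker\,\rho)=\Z .$$
\end{theorem}

The idea of the proof is as follows. The Schr\"odinger action at a root of unity $q$ can be rescaled so that its cocycle is pulled back from $\Sp(2g,\Z)$. After this rescaling, $f\in J_3$ acts by the scalar $q^{\pm24\lambda(f)}$. Suppose that $\lambda(J_k)\subset n\Z$, and take $q$ of order $24n$. Then the action factors through a finite index subgroup of $\Mod/J_k$, and such a subgroup contains a copy of a finite index subgroup of $\Sp(2g,\Z)$. By a theorem of Deligne \cite{De}, that copy can carry the cocycle on a finite dimensional space only if $q^{24}=1$. So $n=1$. The argument does not give explicit words in Dehn twists.

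In Section \ref{sec:finite} we apply these results to finite quotients. The {\em finite residual} of a group is the intersection of its finite index subgroups. Put
$$\I_{(k)}=\{f\in\I\;|\;f^n\in\gamma_k\I\text{ for some }n\geq1\}.$$

\begin{theorem}\label{thm:residual}
Let $g\geq 3$ and $k\geq 3$. The finite residual of $\Mod/\I_{(k)}$ is central and infinite cyclic. It lies in $J_k/\I_{(k)}$, and $\lambda$ maps it isomorphically onto $\Z$.
\end{theorem}

Deligne's theorem has been applied to mapping class groups before. The closest work is by Nowak \cite{No}, who used it to show that quotients of the mapping class group by terms of the lower central series of the Torelli group contain an element of infinite order dying in every finite quotient. Theorem \ref{thm:residual} determines all such elements in $\Mod/\I_{(k)}$. Its rational counterpart is Hain's central extension \cite{Ha1,Ha2}, which we use as an upper bound. The contrast between finite quotients of symplectic and mapping class groups was studied by Funar--Pitsch \cite{FP} and Putman \cite{Pu}. Krannich and Randal-Williams \cite{KR} used Deligne's theorem to show that some mapping class groups of high dimensional manifolds are not residually finite. What is new here is the exact integral statement for the Casson invariant.

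Section \ref{sec:prelim} collects the theorems of Morita and Deligne and constructs the rescaled Schr\"odinger action. Theorems \ref{thm:main} and \ref{thm:unipotent} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:residual} in Section \ref{sec:finite}. The Appendix contains a splitting lemma for algebraic groups.

\section{Cocycles and Schr\"odinger representations}\label{sec:prelim}

\subsection{The core of the Casson invariant}
We denote by $f_*\in\Sp(2g,\Z)$ the action of $f\in\Mod$ on $H$. Let $\tau$ be Meyer's signature cocycle \cite{Me2}. It is an integer valued 2-cocycle on $\Sp(2g,\Z)$ with $\tau(1,A)=\tau(A,1)=0$.

\begin{theorem}[Morita \cite{Mo1,Mo2}]\label{thm:morita}
There are maps $t:\Mod\to H$, $f\mapsto t_f$, and $d:\Mod\to\Z$, and signs $\varepsilon,\varepsilon',\varepsilon''\in\{\pm1\}$, with the following properties.
\begin{enumerate}
\item We have $t_{fh}=t_h+h_*^{-1}(t_f)$, and $t_f=0$ for $f\in J_2$.
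\item With $c(f,h)=h_*^{-1}(t_f).t_h$, we have
$$d(fh)=d(f)+d(h)+\varepsilon\, c(f,h)+3\varepsilon'\,\tau(f_*,h_*).$$
\item For $f\in J_3$, we have $d(f)=24\,\varepsilon''\lambda(f)$.
\item For $f,h\in\I$, the integer $\lambda(hf)-\lambda(h)-\lambda(f)$ is even. It is zero if $f\in J_2$.
\end{enumerate}
\end{theorem}

The signs depend on orientation conventions and will play no role. The function $d$ is called the {\em core} of the Casson invariant. Item (3) is Morita's formula expressing $\lambda\pm d/24$ on $J_2$ through the second Johnson homomorphism, whose kernel is $J_3$. All the objects involved are compatible with adding handles, so the case $g=2$ follows from the case $g=3$ by restriction.

By (1) and (2),
\begin{equation}\label{eq:additive}
d(hf)=d(h)+d(f)=d(fh)\qquad\text{for } f\in J_2,\ h\in\Mod .
\end{equation}
Hence the restriction of $d$ to $J_2$ is a homomorphism, and it is invariant under conjugation by $\Mod$.

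\subsection{The rescaled Schr\"odinger action}
Let $q\in\C$ be a root of unity of order $p$. Put $p'=p$ for odd $p$ and $p'=p/2$ for even $p$. Choose a decomposition $H=L\oplus L^\vee$ into Lagrangians. The {\em Schr\"odinger representation} $W_q$ has a basis $v_b$ indexed by $b\in L^\vee/p'L^\vee$, and the action $\varrho$ of $\Heis(\Sigma)$ is given by
$$\varrho(1,0)v_b=q\,v_b,\qquad \varrho(0,y)v_b=v_{b+y},\qquad \varrho(0,x)v_b=q^{2x.b}\,v_b$$
for $x\in L$ and $y\in L^\vee$. These operators satisfy the relation $(0,x)(0,y)=(2x.y,0)(0,y)(0,x)$, so they define a representation for every $p$.

The element $(0,px+py)=(-p^2x.y,0)(0,px)(0,py)$ acts trivially. Moreover $(0,z)(0,pw)=(p\,z.w,\,z+pw)$ for $z,w\in H$. Therefore
\begin{equation}\label{eq:modp}
\varrho(0,z)\ \text{ depends only on the class of $z$ in } H/pH .
\end{equation}

Let $\Mod[p]$ be the finite index subgroup of mapping classes acting trivially on $H/pH$. It contains $\I$. For $f\in\Mod[p]$ we set
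$$\mathcal R_q(f)=q^{\varepsilon d(f)}\,\varrho(0,t_f)\in\GL(W_q).$$
The factor $\varrho(0,t_f)$ is the one by which the projective action of \cite[Section 4]{ABB} differs from the Weil representation, except that the crossed homomorphism is divided by $2$ there. By restricting to $\Mod[p]$ we avoid the Weil representation and can allow even $p$. This is needed for the Rochlin invariant.

\begin{proposition}\label{prop:schrodinger}
For $f,h\in\Mod[p]$,
$$\mathcal R_q(f)\,\mathcal R_q(h)=q^{-3\varepsilon\varepsilon'\tau(f_*,h_*)}\,\mathcal R_q(fh).$$For $u\in J_2$, we have $\mathcal R_q(fu)=q^{\varepsilon d(u)}\,\mathcal R_q(f)$.
\end{proposition}

\begin{proof}
Since $h_*$ is the identity modulo $p$, we have $t_{fh}\equiv t_f+t_h$ modulo $pH$ and $c(f,h)\equiv t_f.t_h$ modulo $p$. By \eqref{eq:modp},
$$\varrho(0,t_f)\,\varrho(0,t_h)=q^{t_f.t_h}\varrho(0,t_f+t_h)=q^{c(f,h)}\varrho(0,t_{fh}).$$
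By Theorem \ref{thm:morita}(2),
$$\varepsilon d(f)+\varepsilon d(h)+c(f,h)=\varepsilon d(fh)-3\varepsilon\varepsilon'\tau(f_*,h_*).$$
This gives the first formula. The second follows from $t_{fu}=t_f$ and \eqref{eq:additive}.
\end{proof}

So the cocycle $q^{\pm 3\tau}$ occurs on a finite dimensional space for every root of unity $q$, as long as we work with mapping classes. For the symplectic group the situation is different.

\subsection{Deligne's extension}
Let
$$1\to\langle z\rangle\to\widetilde{\Sp}(2g,\Z)\to\Sp(2g,\Z)\to1$$
be the central extension obtained by restricting the universal cover of $\Sp(2g,\R)$. Here $z$ generates $\pi_1(\Sp(2g,\R))\cong\Z$. Choose a normalized integral 2-cocycle $e$ for this extension. Up to sign, its class is the first Chern class.

\begin{theorem}[Deligne \cite{De}]\label{thm:deligne}
For $g\geq2$, every finite index subgroup of $\widetilde{\Sp}(2g,\Z)$ contains $z^2$.
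\end{theorem}

We also need the signature formula of Atiyah and Meyer \cite{At,Me1,Me2}. It says that the signature of a flat symplectic bundle over a closed oriented surface is four times its first Chern number, up to a universal sign. In other words, for a suitable sign the class $[\tau]\mp4[e]$ vanishes on $H_2(\Sp(2g,\Z),\Z)$.

\begin{lemma}\label{lem:24}
Let $g\geq 2$, let $\Lambda\subset\Sp(2g,\Z)$ have finite index, and let $W\neq0$ be a finite dimensional complex vector space. Suppose that $q\in\C^*$ and that a map $R:\Lambda\to\GL(W)$ satisfies
$$R(A)R(B)=q^{3\tau(A,B)}R(AB)\qquad\text{for all }A,B\in\Lambda .$$
Then $q^{24}=1$.
\end{lemma}

\begin{proof}
By the universal coefficient theorem, the class $[\tau]\mp4[e]$ comes from $\mathrm{Ext}(H_1(\Sp(2g,\Z),\Z),\Z)$. By naturality it restricts to zero on the commutator subgroup of $\Sp(2g,\Z)$. This subgroup has index $2$ for $g=2$ and index $1$ for $g\geq3$. After intersecting $\Lambda$ with it, we find a function $\beta:\Lambda\to\Z$ with
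$$\tau(A,B)=\pm4e(A,B)+\beta(A)+\beta(B)-\beta(AB).$$
The map $R'(A)=q^{-3\beta(A)}R(A)$ then satisfies
$$R'(A)R'(B)=q^{\pm12e(A,B)}R'(AB).$$
Hence $R'$ defines a linear representation of the preimage $\widetilde\Lambda\subset\widetilde{\Sp}(2g,\Z)$ of $\Lambda$, in which $z$ acts by the scalar $q^{\pm12}$.

The group $\widetilde\Lambda$ is finitely generated. By Malcev's theorem its image in $\GL(W)$ is residually finite. Finite index subgroups of $\widetilde\Lambda$ have finite index in $\widetilde{\Sp}(2g,\Z)$, so they all contain $z^2$ by Theorem \ref{thm:deligne}. Thus $z^2$ acts trivially on $W$, and $q^{24}=1$.
\end{proof}

\section{Proofs}\label{sec:proofs}

Let $P\subset\I$ be a normal subgroup of $\Mod$. A {\em virtual section} of $\Mod/P$ is a homomorphism $s:\Lambda\to\Mod/P$, defined on a finite index subgroup $\Lambda\subset\Sp(2g,\Z)$, whose composition with the projection to $\Sp(2g,\Z)$ is the inclusion. The next proposition is the main step.

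\begin{proposition}\label{prop:section}
Let $g\geq 2$, and let $P\subset J_3$ be a normal subgroup of $\Mod$ such that $\Mod/P$ has a virtual section. Then $\lambda(P\cap\Gamma)=\Z$ for every finite index subgroup $\Gamma$ of $\Mod$.
\end{proposition}

\begin{proof}
By \eqref{eq:additive}, $d(P\cap\Gamma)=D\Z$ for some integer $D\geq0$. By Theorem \ref{thm:morita}(3), $24$ divides $D$, and we have to show that $D=24$.

Let $q$ be any root of unity with $q^D=1$, and let $p$ be its order. Put $\Gamma'=\Gamma\cap\Mod[p]$, and let $\overline\Gamma$ be its image in $\Mod/P$. This image has finite index. Given a virtual section $s$, the subgroup $\Lambda=s^{-1}(\overline\Gamma)$ therefore has finite index in $\Sp(2g,\Z)$.

For each $A\in\Lambda$ choose $f_A\in\Gamma'$ representing $s(A)$. Then $(f_A)_*=A$. Since $s$ is a homomorphism,
$$f_Af_B=f_{AB}\,u_{A,B}\qquad\text{with}\quad u_{A,B}\in P\cap\Gamma'.$$
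The integer $d(u_{A,B})$ is a multiple of $D$, so $q^{d(u_{A,B})}=1$. Proposition \ref{prop:schrodinger} now gives
$$\mathcal R_q(f_A)\,\mathcal R_q(f_B)
=q^{-3\varepsilon\varepsilon'\tau(A,B)}\,\mathcal R_q(f_{AB}\,u_{A,B})
=q^{-3\varepsilon\varepsilon'\tau(A,B)}\,\mathcal R_q(f_{AB}).$$
We apply Lemma \ref{lem:24} to the map $A\mapsto\mathcal R_q(f_A)$ and the number $q^{-\varepsilon\varepsilon'}$, and obtain $q^{24}=1$.

We have shown that every root of unity with $q^D=1$ satisfies $q^{24}=1$. This excludes $D=0$ and implies that $D$ divides $24$. Hence $D=24$.
\end{proof}

The hypothesis on $P$ cannot be dropped. For example, $d$ vanishes on $\gamma_3\I$, because $\gamma_3\I\subset[\I,J_2]$ and $d$ is invariant under conjugation on $J_2$.

To apply the proposition we realize $J_k$ as the kernel of a linear representation. Let $\mathfrak a$ be the augmentation ideal of $\Q[\pi]$, and let $\rho_k$ be the representation of $\Mod$ on the finite dimensional space $\Q[\pi]/\mathfrak a^{k+1}$. Since $\pi$ is free, Magnus' theorem gives
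$$\pi\cap(1+\mathfrak a^{k+1})=\gamma_{k+1}\pi,\qquad \mathfrak a^j/\mathfrak a^{j+1}\cong (H\otimes\Q)^{\otimes j}.$$
Thus $\Ker\,\rho_k=J_k$, the Torelli group acts unipotently, and $H\otimes\Q$ is a subquotient of $\rho_k$. In particular $\I/J_k$ is torsion free.

\begin{proof}[{\bf Proof of Theorem \ref{thm:unipotent}}]
Consider the representation $\rho\oplus\rho_3$. Its kernel is $P=J_3\cap\Ker\,\rho$. The Torelli group acts unipotently in it, and it has $H\otimes\Q$ as a subquotient. By Lemma \ref{lem:split} in the Appendix, $\Mod/P$ has a virtual section. Proposition \ref{prop:section} gives $\lambda(P\cap\Gamma)=\Z$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Apply Theorem \ref{thm:unipotent} to $\rho=\rho_k$, whose kernel is $J_k\subset J_3$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:rochlin}}]
Since the filtration is decreasing, we may assume $k\geq3$. The first statement is Theorem \ref{thm:main} for $g=2$. In any genus $g\geq2$, the same theorem gives $f\in J_k$ with $\lambda(f)=1$. By Theorem \ref{thm:morita}(4), the Rochlin invariant is a homomorphism $\I\to\Z/2\Z$. It is non zero on $f$, so $f\notin[\I,\I]$.
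\end{proof}

\section{Finite quotients}\label{sec:finite}

\subsection{Homology spheres}
Our first application shows that the Casson invariant can be changed at will, without raising the genus of the splitting and without changing the small finite quotients of the fundamental group.

\begin{corollary}\label{cor:twist}
Let $g\geq2$ and $h\in\I$. For all $k,n\geq1$ and $l\in\Z$, there is $f\in J_k$ such that
$$\lambda(S^3_{hf})=\lambda(S^3_h)+l$$
and the groups $\pi_1(S^3_{hf})$ and $\pi_1(S^3_h)$ have the same quotients of order at most $n$.
\end{corollary}

\begin{proof}
We may assume $k\geq3$. Let $K$ be the intersection of all normal subgroups of $\pi$ of index at most $n$. It is characteristic and has finite index. So the subgroup $\Gamma$ of mapping classes acting trivially on $\pi/K$ has finite index in $\Mod$. Choose $f\in J_k\cap\Gamma$ with $\lambda(f)=l$. The formula for the Casson invariant follows from Theorem \ref{thm:morita}(4).

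Let $N_1$ and $N_2$ be the kernels of the maps from $\pi$ to the fundamental groups of the two handlebodies. By van Kampen's theorem, $\pi_1(S^3_h)=\pi/N_1h(N_2)$. Every quotient of this group of order at most $n$ factors through $\pi/N_1h(N_2)K$. The same holds for $hf$ in place of $h$, and $hf(N_2)K=h(N_2)K$ because $f\in\Gamma$.
\end{proof}

\subsection{The finite residual}
From now on $g\geq 3$, so that $\I$ is finitely generated by Johnson's theorem \cite{Jo1}. Let $\mathcal T$ be the Malcev completion of $\I$ over $\Q$. Let $\mathcal G$ be the completion of $\Mod$ relative to the symplectic representation. It is a proalgebraic group over $\Q$ which fits into an extension
$$1\to\mathcal U\to\mathcal G\to\Sp_{2g}\to1$$
with $\mathcal U$ prounipotent. It comes with a homomorphism $\Mod\to\mathcal G(\Q)$ lifting $f\mapsto f_*$.

\begin{theorem}[Hain \cite{Ha1}, {\cite[Section 3]{Ha2}}]\label{thm:hain}
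For $g\geq3$, the induced map $\mathcal T\to\mathcal U$ is surjective, and its kernel is central and one dimensional.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:residual}}]
We have $\gamma_k\I\subset J_k$, and $\I/J_k$ is torsion free. So $\I_{(k)}\subset J_k$. The homomorphism $d:J_2\to\Z$ vanishes on $\gamma_3\I$, hence on $\I_{(k)}$. Therefore $\lambda$ descends to a homomorphism on $J_3/\I_{(k)}$ which is invariant under conjugation.

The group $\I/\I_{(k)}$ is finitely generated, torsion free and nilpotent. It embeds in its Malcev completion $\mathcal T/\gamma_k\mathcal T$. By Theorem \ref{thm:hain}, the map
$$\mathcal T/\gamma_k\mathcal T\longrightarrow\mathcal U/\gamma_k\mathcal U$$
is surjective with kernel of dimension at most one. In particular $\mathcal G/\gamma_k\mathcal U$ is a linear algebraic group over $\Q$. Choose a faithful representation of it, and let $\rho$ be the resulting representation of $\Mod$. The Torelli group acts unipotently in $\rho$.

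Put $P=\Ker\,\rho$, so that $\I_{(k)}\subset P\subset\I$, and put $C=P/\I_{(k)}$. The group $C$ is finitely generated and embeds in $\Q$. Hence it is trivial or infinite cyclic.

Theorem \ref{thm:unipotent}, applied to $\rho\oplus\rho_k$, shows that
\begin{equation}\label{eq:onto}
\lambda(P\cap J_k\cap\Gamma)=\Z
\end{equation}
for every finite index subgroup $\Gamma$ of $\Mod$. So $(P\cap J_k)/\I_{(k)}$ is a non trivial subgroup of $C$. It follows that $C$ is infinite cyclic and that $P\cap J_k$ has finite index in $P$. Since $\I/J_k$ is torsion free, we get $P\subset J_k$. Now $\lambda:C\to\Z$ is surjective, hence bijective. As $C$ is normal and $\lambda$ is invariant under conjugation, $C$ is central.

If $\Gamma$ has finite index and contains $\I_{(k)}$, then \eqref{eq:onto} shows that $\Gamma/\I_{(k)}$ contains $C$. So $C$ lies in the finite residual of $\Mod/\I_{(k)}$. Conversely, $\Mod/P$ is a finitely generated linear group, hence residually finite. So the finite residual is exactly $C$.
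\end{proof}

The Rochlin invariant gives an analogous phenomenon already for the abelianization of the Torelli group.

\begin{corollary}
For $g\geq3$, the finite residual of $\Mod/[\I,\I]$ contains a torsion element with non zero Rochlin invariant. In particular, this group is not residually finite.
\end{corollary}

\begin{proof}
By Johnson's computation of the abelianization of $\I$ \cite{Jo3}, the group $J_2/[\I,\I]$ is finite. For a finite index subgroup $\Gamma$ of $\Mod$ containing $[\I,\I]$, let $X_\Gamma$ be the set of elements of $(J_2\cap\Gamma)/[\I,\I]$ with non zero Rochlin invariant. Each $X_\Gamma$ is non empty by Theorem \ref{thm:main}, and $X_{\Gamma\cap\Gamma'}=X_\Gamma\cap X_{\Gamma'}$. These are subsets of one finite set, so they have a common element.
\end{proof}

\section{Appendix}

We prove the splitting lemma used in Section \ref{sec:proofs}. It is an application of standard results on arithmetic groups, the main one being superrigidity.

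\begin{theorem}[Bass--Milnor--Serre {\cite[Theorem 16.2]{BMS}}]\label{thm:bms}
Let $g\geq2$. Every homomorphism $\Sp(2g,\Z)\to\GL_n(\Q)$ agrees on a finite index subgroup with a morphism of algebraic groups $\Sp_{2g}\to\GL_n$ defined over $\Q$.
\end{theorem}

\begin{lemma}\label{lem:split}
Let $g\geq 2$, and let $\rho:\Mod\to\GL(V)$ be a finite dimensional representation over $\Q$. Assume that $\I$ acts unipotently and that $H\otimes\Q$ is a subquotient of $V$. Then $\Ker\,\rho\subset\I$, and $\Mod/\Ker\,\rho$ has a virtual section.
\end{lemma}

\begin{proof}
The inclusion $\Ker\,\rho\subset\I$ is clear. We proceed in three steps.

{\em Step 1: the representation is integral.} Define $V_0=0$ and $V_{i+1}/V_i=(V/V_i)^{\I}$. By Kolchin's theorem this flag exhausts $V$. It is invariant under $\Mod$ because $\I$ is normal. Each quotient $V_{i+1}/V_i$ is a representation of $\Sp(2g,\Z)$. By Theorem \ref{thm:bms}, a finite index subgroup preserves a lattice in it, and then so does the whole group $\Sp(2g,\Z)$.

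In a suitable basis, $\rho$ is therefore block triangular with integral diagonal blocks. Choose a finite generating set of $\Mod$ closed under inversion, and a common denominator of the entries of its matrices. Rescaling the blocks of the basis by successive powers of this denominator makes all these matrices integral. So we may assume $\rho(\Mod)\subset\GL_m(\Z)$.

{\em Step 2: an algebraic section.} Let $G$ and $U$ be the Zariski closures of $\rho(\Mod)$ and $\rho(\I)$. They are defined over $\Q$, and $U$ is a unipotent normal subgroup of $G$. The representation $\rho$ induces a homomorphism
$$\bar\rho:\Sp(2g,\Z)\to(G/U)(\Q).$$
Embed $G/U$ in a general linear group and apply Theorem \ref{thm:bms}. We get a morphism $\varphi$ from $\Sp_{2g}$, defined over $\Q$, which agrees with $\bar\rho$ on a finite index subgroup $\Lambda_1$. It takes values in $G/U$ because $\Lambda_1$ is Zariski dense in $\Sp_{2g}$.

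The pull back of $G\to G/U$ along $\varphi$ is an extension of $\Sp_{2g}$ by $U$. It splits over $\Q$ by the Levi decomposition \cite{Mos}. Hence $\varphi$ lifts to a morphism $\psi:\Sp_{2g}\to G$ defined over $\Q$. Since $\psi$ maps some congruence subgroup into $\GL_m(\Z)$, there is a finite index subgroup $\Lambda_2\subset\Lambda_1$ with $\psi(\Lambda_2)\subset\GL_m(\Z)$.

Write $U(\Z)=U(\Q)\cap\GL_m(\Z)$. For $A\in\Lambda_2$ and $f\in\Mod$ with $f_*=A$, the matrices $\psi(A)$ and $\rho(f)$ have the same image in $G/U$. Thus
\begin{equation}\label{eq:coset}
\psi(A)\in U(\Z)\,\rho(f).
\end{equation}

{\em Step 3: passing to a finite index subgroup.} The group $\rho(\I)$ is discrete and Zariski dense in the unipotent group $U(\R)$. So it is cocompact \cite[Theorem 2.1]{Ra}, and it has finite index in $U(\Z)$. It follows that $\rho(\Mod)$ has finite index in the group $U(\Z)\rho(\Mod)$. The latter contains $\psi(\Lambda_2)$ by \eqref{eq:coset}. Therefore
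$$\Lambda=\{A\in\Lambda_2\;|\;\psi(A)\in\rho(\Mod)\}$$
is a finite index subgroup of $\Sp(2g,\Z)$.

Finally, $\rho(\I)$ acts trivially on the subquotient $H\otimes\Q$ of $V$, hence so does $U$. By \eqref{eq:coset}, $\psi(A)$ acts on this subquotient as $A$. So
$$\psi:\Lambda\to\rho(\Mod)\cong\Mod/\Ker\,\rho$$
is a virtual section.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} A.~Andreev, A.~Beliakova and C.~Blanchet, \emph{Abelian TQFTS and Schr\"odinger local systems}, Quantum Topol. 15 (2024); arXiv:2306.10725.

\bibitem{At} M.~F.~Atiyah, \emph{The signature of fibre-bundles}, in: Global Analysis, Univ. Tokyo Press, 1969, 73--84.

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ ($n\geq3$) and $Sp_{2n}$ ($n\geq2$)}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{BC} J.~Birman and R.~Craggs, \emph{The $\mu$-invariant of 3-manifolds and certain structural properties of the group of homeomorphisms of a closed, oriented 2-manifold}, Trans. Amer. Math. Soc. 237 (1978), 283--309.

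\bibitem{BPS} C.~Blanchet, M.~Palmer and A.~Shaukat, \emph{Heisenberg homology on surface configurations}, arXiv:2109.00515.

\bibitem{De} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978), A203--A208.

\bibitem{Fa} Q.~Faes, \emph{Triviality of the $J_4$-equivalence among homology 3-spheres}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{FP} L.~Funar and W.~Pitsch, \emph{Finite quotients of symplectic groups vs mapping class groups}, North-West. Eur. J. Math. 8 (2022).

\bibitem{Ha1} R.~Hain, \emph{Completions of mapping class groups and the cycle $C-C^-$}, Contemp. Math. 150 (1993), 75--105.

\bibitem{Ha2} R.~Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. 10 (1997), 597--651.

\bibitem{Jo1} D.~Johnson, \emph{The structure of the Torelli group I: a finite set of generators for $\mathcal I$}, Ann. of Math. 118 (1983), 423--442.

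\bibitem{Jo3} D.~Johnson, \emph{The structure of the Torelli group III: the abelianization of $\mathcal I$}, Topology 24 (1985), 127--144.

\bibitem{KR} M.~Krannich and O.~Randal-Williams, \emph{Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math. Acad. Sci. Paris 358 (2020), 469--473.

\bibitem{MM} G.~Massuyeau and J.-B.~Meilhan, \emph{Equivalence relations for homology cylinders and the core of the Casson invariant}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Me1} W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonner Math. Schriften 53 (1972).

\bibitem{Me2} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973), 239--264.

\bibitem{Mo1} S.~Morita, \emph{Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I}, Topology 28 (1989), 305--323.

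\bibitem{Mo2} S.~Morita, \emph{On the structure of the Torelli group and the Casson invariant}, Topology 30 (1991), 603--621.

\bibitem{Mos} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

\bibitem{No} P.~W.~Nowak, \emph{Property $(T)$ and nonlinearity of mapping class group quotients}, arXiv:2609.12196.

\bibitem{Pi} W.~Pitsch, \emph{Integral homology 3-spheres and the Johnson filtration}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{PR} W.~Pitsch and R.~Riba, \emph{Finite type invariants in low degrees and the Johnson filtration}, preprint, 2023.

\bibitem{Pu} A.~Putman, \emph{The Picard group of the moduli space of curves with level structures}, Duke Math. J. 161 (2012), 623--674.

\bibitem{Ra} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\end{thebibliography}

\end{document}
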